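\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\alg}{\mathcal{B}}
\newcommand{\mean}{\mathfrak{m}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\Ein}{\operatorname{Ein}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Infinite Sumsets in the Primes]{Infinite Sumsets in the Primes under the Elliott--Halberstam Conjecture}
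\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming the Elliott--Halberstam conjecture, we prove that the primes contain a sumset $B+C$, where $B,C\subset\N$ are infinite. This was previously known only under the prime tuples conjecture. The proof rests on two unconditional results. One is a sharp second moment criterion for a set, possibly of density zero, to contain an infinite sumset. The other is an upper bound sieve for the primes in a sequence with level of distribution $1-t$, which for small $t$ replaces the classical constant $2/(1-t)$ by $2+\exp(-t^{-1/9})$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Moreira, Richter and Robertson~\cite{MRR} confirmed a conjecture of Erd\H{o}s by showing that each subset of $\N$ with positive upper density contains a sumset $B+C=\{b+c:b\in B,\ c\in C\}$ of two infinite sets. Kra, Moreira, Richter and Robertson then obtained any number of summands~\cite{KMRR} and went on to prove a density finite sums theorem~\cite{KMRR2}. The theorem of~\cite{KMRR} is now known in all countably infinite abelian groups~\cite{AJS,LS}. Positive density is essential to each of these arguments.

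The foremost example of density zero is the set $\PP$ of primes. Whether $\PP$ contains a sumset of two infinite sets is asked in \cite[Question 6.4]{MRR}, and the problem is raised again in \cite[Section 8.1]{KMRR}. Granville~\cite{Granville} gave a positive answer under the Hardy--Littlewood prime tuples conjecture. Unconditionally, Tao and Ziegler~\cite{TZ} found half of a sumset: increasing sequences $(b_i)$ and $(c_j)$ such that $b_i+c_j$ is prime whenever $i<j$. As they observe, there are subsets of $\PP$ with relative density one that contain no such configuration, so the problem cannot be solved by transference from the dense case.

We show that the full sumset follows from the equidistribution of primes in arithmetic progressions alone. The \emph{Elliott--Halberstam conjecture}~\cite{EH} asserts that
\begin{equation}\label{eq:EH}
\sum_{q\le x^\theta}\ \max_{(a,q)=1}\Bigl|\pi(x;q,a)-\frac{\pi(x)}{\varphi(q)}\Bigr|\ll_{\theta,r}\frac{x}{(\log x)^r}
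\end{equation}
for all $\theta<1$ and $r>0$. For $\theta<1/2$ this is the Bombieri--Vinogradov theorem.

\begin{Theorem}\label{thm:main}
Assume the Elliott--Halberstam conjecture. Then there are infinite sets $B,C\subset\N$ such that $b+c$ is prime for all $b\in B$ and $c\in C$.
\end{Theorem}

We do not obtain an unconditional result, but the hypothesis is of a different nature from Granville's. The prime tuples conjecture makes any prescribed admissible tuple prime infinitely often, and so it allows $B$ and $C$ to be chosen greedily. The Elliott--Halberstam conjecture is not known to do this for a single prescribed pair, because of the parity barrier in sieve theory. Theorem~\ref{thm:main} shows that this barrier does not stand in the way of $B+C$.

The closest earlier work is~\cite{TZ}. There a sequence of finite sets of shifts is fixed in advance, and a product of Maynard's sieve weights~\cite{Maynard} yields in the limit a random infinite pattern of primes, controlled by the second moment method of Banks, Freiberg and Maynard~\cite{BFM}. We adopt this framework. By itself it gives only half of a sumset, since the sieve decides which shifts become prime, and the integers that it produces play no role as shifts. For a full sumset every integer must play both roles. We therefore draw the shifts at random from the sieve measures themselves, which leads to the following notion.

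Let $\Omega$ be the compact space of all subsets of $\N$. For finite $S\subset\N$ put $[S]=\{\omega\in\Omega:S\subset\omega\}$, abbreviated to $[c]$ or $[c,c']$ when $S$ has one or two elements. Given $A\subset\N$, each shift $A-n=\{c\in\N:n+c\in A\}$ is a point of $\Omega$.

\begin{Definition}\label{def:regular}
Let $A\subset\N$ and $\kappa\ge1$. A Borel probability measure $\nu$ on $\Omega$ is \emph{$\kappa$-regular} for $A$ if there are finite sets $Q_j\subset\N$ with $\min Q_j\to\infty$ and numbers $\alpha_j>0$ with $\alpha_j|Q_j|\to\infty$ such that
\begin{enumerate}
\item[(R1)] $|Q_j|^{-1}\sum_{c\in Q_j}\delta_{A-c}\to\nu$ in the weak* topology;
\item[(R2)] $\nu([c])=\alpha_j$ for all $c\in Q_j$;
\item[(R3)] $\nu([c,c'])\le(\kappa+o(1))\alpha_j^2$ as $j\to\infty$, uniformly for distinct $c,c'\in Q_j$.
\end{enumerate}
\end{Definition}

No shift invariance is asked of $\nu$, and the numbers $\alpha_j$ may tend to zero. Our second result is one answer to \cite[Question 8.3]{KMRR}, which asks for pseudorandomness conditions that force a set to contain an infinite sumset.

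\begin{Theorem}\label{thm:criterion}
Let $A\subset\N$. For each $l\ge0$ let $\eta_l\ge0$ and let $\nu_l$ be a $(2+\eta_l)$-regular measure for $A$. Assume that for every finite $S\subset\N$
\begin{equation}\label{eq:compatible}
\nu_l([S])>0\text{ for some }l\quad\Longrightarrow\quad\nu_i([S])^2>\eta_i\text{ for some }i.
\end{equation}
Then $A$ contains a sumset of two infinite sets. In particular, this is so whenever $A$ has a $2$-regular measure.
\end{Theorem}

The idea is that a $\kappa$-regular measure defines a directed graph on $\Omega$ with edge density at least $1/\kappa$. A positive measure of edges that run in both directions produces a sumset, and for $\kappa<2$ such edges must exist. This is analogous to the theorem of~\cite{DGJLLM} on sets of density greater than $1/2$. When $\kappa=2$ the only alternative is a tournament, and a tournament produces a sumset for a different reason. For every $\kappa>2$ there are sets with a $\kappa$-regular measure and no infinite sumset (Example~\ref{ex:sharp}).

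For the primes, $\kappa$ is the constant in an upper bound sieve for prime pairs. The Bombieri--Vinogradov theorem gives constants close to $4$, as in~\cite{BFM}, and the parity barrier lies at $2$. Under \eqref{eq:EH} one still does not reach $2$, because Maynard's weights consume a positive part $t$ of the level of distribution, leaving the classical constant $2/(1-t)$. We can make $t$ smaller, but this shrinks the measure of $[S]$ by a large power of $t$. To verify \eqref{eq:compatible} we therefore need a sieve whose excess over $2$ decays faster than every power of $t$. Call a positive integer \emph{$z$-rough} if it has no prime factor $p\le z$, let $\gamma$ be Euler's constant, and put
\[
\eta(t)=\exp(-t^{-1/9}).
\]

\begin{Theorem}\label{thm:sieve}
There is $t_0\in(0,1/10)$ such that the following holds. Let $0<t\le t_0$ and $0<\eps\le t^2$, and let $x$ be sufficiently large in terms of $t$ and $\eps$. Let $a\colon\N\to[0,\infty)$ be supported on the $x^\eps$-rough integers in $(x,3x]$, let $X>0$, and put
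\[
R=\sum_{\substack{d\le x^{1-t}\\ d\text{ is }x^\eps\text{-rough}}}\Bigl|\sum_{n:\,d\mid n}a(n)-\frac Xd\Bigr|.
\]
Then
\[
\sum_{p\in\PP}a(p)\le\bigl(2+\eta(t)\bigr)e^\gamma\eps X+O_t(R).
\]
\end{Theorem}

Here $e^\gamma\eps X$ is the expected weight of the primes. The limiting constant $2$ is familiar from Selberg's parity example and Bombieri's asymptotic sieve~\cite{Bombieri}; see~\cite{Ford,FM} for the limitations of sieves at a fixed level. What is new is the rate of convergence. The proof imitates a zero-free region argument inside an algebra of arithmetic functions.

Section~\ref{sec:prelim} collects standard facts. In Section~\ref{sec:regular} we prove Theorem~\ref{thm:criterion} and use it to reduce Theorem~\ref{thm:main} to Theorem~\ref{thm:measures}, which provides regular measures for the shifted primes. Theorem~\ref{thm:sieve} is proved in Section~\ref{sec:sieve}. The sieve weights are prepared in Section~\ref{sec:weights} and assembled in Section~\ref{sec:construction}, and Section~\ref{sec:questions} lists some questions. The logical structure is
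\[
\text{Theorem~\ref{thm:sieve} and \eqref{eq:EH}}
\ \overset{\text{Sec.~\ref{sec:weights}, \ref{sec:construction}}}{\Longrightarrow}\
\text{Theorem~\ref{thm:measures}}
\ \overset{\text{Sec.~\ref{sec:regular}}}{\Longrightarrow}\
\text{Theorem~\ref{thm:main}}.
\]

\section{Preliminaries}\label{sec:prelim}

\subsection*{Arithmetic functions}
The letter $p$ always denotes a prime. We write $\mu$, $\Lambda$, $\tau$ and $\varphi$ for the M\"obius, von Mangoldt, divisor and Euler functions. Given the large parameter $x$, put
\[
\ell(m)=\frac{\log m}{\log x},\qquad \tL(m)=\frac{\Lambda(m)}{\log x},\qquad\text{so that}\qquad\sum_{q\mid m}\tL(q)=\ell(m).
\]

\subsection*{Rough numbers}
Fix $0<\sigma\le u\le1$. An $x^\sigma$-rough integer $m\le3x$ has $O_\sigma(1)$ divisors. For large $x$, Mertens' theorem gives
\begin{equation}\label{eq:mertens}
\sum_{\substack{m\le x^u\\ m\text{ is }x^\sigma\text{-rough}}}\frac{\tau(m)^r}{m}\ll_r\Bigl(\frac u\sigma\Bigr)^{2^r}\qquad(r\ge0).
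\end{equation}

\subsection*{The fundamental lemma}
We use the fundamental lemma of sieve theory in the following form (see \cite[Fundamental Lemma 6.3]{IK}).

\begin{Lemma}\label{lem:fl}
Let $k\ge1$ and let $\mathcal P$ be a set of primes not exceeding $z$. Suppose we are given a finite set with non-negative weights and a subset $E_p$ for each $p\in\mathcal P$. For squarefree $e$ composed of primes in $\mathcal P$, write the weight of $\bigcap_{p\mid e}E_p$ as $X\prod_{p\mid e}\beta(p)+r_e$, where $X>0$ and $0\le\beta(p)\le\min\{k/p,1/2\}$. Then for every $s\ge1$ the weight of the points lying in no $E_p$ is
\[
\bigl(1+O_k(\exp(-s))\bigr)X\prod_{p\in\mathcal P}(1-\beta(p))+O\Bigl(\sum_{e\le z^s}|r_e|\Bigr).
\]
\end{Lemma}

\section{Regular measures}\label{sec:regular}

In this section we prove Theorem~\ref{thm:criterion}, show that its constant is sharp, and state the result about primes to which it is applied.

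\subsection{The graph of a regular measure}

\begin{Proposition}\label{prop:graph}
Let $\nu$ be $\kappa$-regular for $A$. There is a Borel set $G\subset\Omega\times\Omega$ with $(\nu\times\nu)(G)\ge1/\kappa$ and the following property. If $E\subset\Omega$ is Borel, $S\subset\N$ is finite, and $G\cap(E\times[S])$ has positive measure, then there are infinitely many $c\in\N$ with
\[
c+S\subset A\qquad\text{and}\qquad\nu(E\cap[c])>0.
\]
\end{Proposition}

\begin{proof}
For clopen $V\subset\Omega$ define
\[
N_j^V=\frac1{\alpha_j|Q_j|}\sum_{\substack{c\in Q_j\\A-c\in V}}1_{[c]}.
\]
By (R1) and (R2) we have $\int N_j^V\,d\nu\to\nu(V)$. The diagonal terms contribute at most $1/(\alpha_j|Q_j|)$ to $\|N_j^V\|_2^2$, so (R1) and (R3) give $\limsup_j\|N_j^V\|_2^2\le\kappa\nu(V)^2$. There are only countably many clopen sets, so after passing to a subsequence each $N_j^V$ converges weakly in $L^2(\nu)$ to some $N^V\ge0$. The map $V\mapsto N^V$ is finitely additive, and
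\[
\int N^V\,d\nu=\nu(V),\qquad\|N^V\|_2^2\le\kappa\nu(V)^2.
\]

Partition $\Omega$ according to the first $r$ coordinates. Put $K_r(\omega,\omega')=N^V(\omega)/\nu(V)$, where $V$ is the cell containing $\omega'$; cells with $\nu(V)=0$ have $N^V=0$ and are ignored. Then $(K_r)$ is a non-negative martingale on $(\Omega\times\Omega,\nu\times\nu)$ with $\|K_r\|_2^2\le\kappa$. Its limit $K$ satisfies $\int K=1$ and $\int K^2\le\kappa$. By the Cauchy--Schwarz inequality, the set $G=\{K>0\}$ has measure at least $1/\kappa$.

If $G\cap(E\times[S])$ has positive measure, then
\[
0<\int_{E\times[S]}K\,d(\nu\times\nu)=\int_EN^{[S]}\,d\nu=\lim_{j\to\infty}\frac1{\alpha_j|Q_j|}\sum_{\substack{c\in Q_j\\c+S\subset A}}\nu(E\cap[c]).
\]
Since $\min Q_j\to\infty$, the conclusion follows.
\end{proof}

\subsection{Building sumsets}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $G_l$ be the set associated with $\nu_l$ by Proposition~\ref{prop:graph}, and let $G_l^*$ be its image under $(\omega,\omega')\mapsto(\omega',\omega)$.

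Suppose first that, for some $l$, the set $\Gamma=G_l\cap G_l^*$ has positive $\nu_l\times\nu_l$-measure. Call a pair $(S,S')$ of finite subsets of $\N$ \emph{good} if $S+S'\subset A$ and $\Gamma\cap([S]\times[S'])$ has positive measure. The pair $(\emptyset,\emptyset)$ is good. Given a good pair, let $E$ be the set of those $\omega\in[S]$ for which $\{\omega'\in[S']:(\omega,\omega')\in\Gamma\}$ has positive measure. Then $G_l\cap(E\times[S'])$ has positive measure, so there is $c\notin S$ with $c+S'\subset A$ and $\nu_l(E\cap[c])>0$. By Fubini's theorem, $(S\cup\{c\},S')$ is good. As $\Gamma$ is symmetric, we can enlarge $S'$ in the same way. Alternating the two steps yields infinite sets $B$ and $C$ with $B+C\subset A$.

Suppose instead that $G_l\cap G_l^*$ is null for every $l$. Then
\begin{equation}\label{eq:tournament}
(\nu_l\times\nu_l)(G_l\cup G_l^*)\ge\frac2{2+\eta_l}\ge1-\eta_l.
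\end{equation}
Now call a finite set $S$ \emph{good} if the sum of any two distinct elements of $S$ lies in $A$ and $\nu_l([S])>0$ for some $l$. The empty set is good. Given a good set $S$, use \eqref{eq:compatible} to find $i$ with $\nu_i([S])^2>\eta_i$. By \eqref{eq:tournament}, the square $[S]\times[S]$ meets $G_i\cup G_i^*$ in positive measure, and by symmetry it meets $G_i$ in positive measure. Proposition~\ref{prop:graph} with $E=[S]$ provides $c\notin S$ such that $S\cup\{c\}$ is good. Iterating, we obtain an infinite set in which any two distinct elements have their sum in $A$. Split it into two infinite sets $B$ and $C$.

The last assertion of the theorem is the case where all $\nu_l$ are equal and all $\eta_l$ vanish.
\end{proof}

\begin{Example}\label{ex:sharp}
The constant $2$ cannot be increased. Let $m\ge3$ be odd, let $D$ consist of the residues $1,\dots,(m-1)/2$ modulo $m$, and put
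\[
A=\{4^n+4^r:1\le r<n,\ n-r\in D\}.
\]
As $n\to\infty$ in the class $i$ modulo $m$, the shift $A-4^n$ tends to $\omega_i=\{4^r:r\ge1,\ i-r\in D\}$. The uniform measure on $\omega_1,\dots,\omega_m$ is $2m/(m-1)$-regular, with $Q_j=\{4^n:j<n\le j+jm\}$ and $\alpha_j=(m-1)/(2m)$.

Suppose that $B+C\subset A$ with $B$ and $C$ infinite, and fix distinct $c,c'\in C$. For large $b\in B$ we have $b+c=4^n+4^r$ and $b+c'=4^n+4^{r'}$ with the same $n$, and $r$ is determined by $c-c'$. So there is an integer $u$ such that $b-u$ is a power of $4$ for all large $b\in B$. This forces $C+u$ to consist of powers of $4$ as well. Passing to infinite subsets, we may assume that the exponents lie in fixed classes $i$ and $i'$ modulo $m$. Then both $i-i'$ and $i'-i$ belong to $D$, which is impossible.
\end{Example}

\subsection{Regular measures for the primes}
The following is our main technical result. Its proof occupies the next three sections.

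\begin{Theorem}\label{thm:measures}
Assume the Elliott--Halberstam conjecture. There are numbers $\eta_l>0$ and $(2+\eta_l)$-regular measures $\nu_l$ for the set $\PP-1$, indexed by $l\ge0$, that satisfy \eqref{eq:compatible}.
\end{Theorem}

\begin{proof}[Proof that Theorem~\ref{thm:measures} implies Theorem~\ref{thm:main}]
Theorem~\ref{thm:criterion} gives infinite sets $B$ and $C$ with $B+C\subset\PP-1$. Hence $(B+1)+C\subset\PP$.
\end{proof}

\section{An upper bound sieve near level one}\label{sec:sieve}

In this section we prove Theorem~\ref{thm:sieve}. We majorize the primes by a convolution $\rho*\tL$, where $\rho\ge0$ is supported on $1$ and on small prime powers and $\sum\rho(m)/m\le2+o(1)$. The task is to show that $a$ gives this majorant its expected weight, up to a very small error.

By scaling we may assume that $e^\gamma\eps X=1$. Put
\[
T=t^{-1/8},\qquad\sigma=t/T=T^{-9},
\]
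so that $T$ is large and $\eps<\sigma$. In this section \emph{rough} means $x^\sigma$-rough, and implied constants are absolute unless marked. We write $\cE$ for any quantity of the form $O_t(R)+o(1)$, where $o(1)$ tends to zero as $x\to\infty$ with $t$ and $\eps$ fixed, uniformly in $a$.

\subsection{A linear functional}
Let $\Delta(n)=a(n)-(\log x)/(2x)$ for rough $n\in(x,3x]$, and let $\Delta(n)=0$ otherwise. For rough $d\le x^{1-2t}$, apply Lemma~\ref{lem:fl} to the multiples of $d$ in $(x,3x]$, with $z=x^\sigma$, $s=T/2$ and $\beta(p)=1/p$. We do so once with the weights $a(n)$ and the primes in $(x^\eps,x^\sigma]$, and once with the constant weight $(\log x)/(2x)$ and all primes up to $x^\sigma$. In both cases the rough multiples of $d$ have total weight
\[
\frac{e^{-\gamma}}{\sigma d}\bigl(1+O(e^{-T/2})\bigr)+O(R_d),
\]
where $\sum_dR_d\le R+o(1)$ because $z^s=x^{t/2}$. Therefore
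\begin{equation}\label{eq:typeI}
\sum_{n:\,d\mid n}\Delta(n)\ll\frac{T^9e^{-T/2}}d+R_d,\qquad\sum_{n:\,d\mid n}|\Delta(n)|\ll\frac{T^9}d+R_d.
\end{equation}

Let $\alg$ be the space of complex functions on the rough integers $m\le x^{1/4}$. Under Dirichlet convolution, restricted to this range, it is a commutative algebra with identity $\delta=1_{\{1\}}$. The norm
\[
\|\xi\|=\sum_m\frac{|\xi(m)|}m\,e^{T\ell(m)/2}
\]
is submultiplicative. Call $\xi\in\alg$ \emph{bounded} if $\max_m|\xi(m)|=O_t(1)$. The convolution of two bounded elements is bounded. Let $\chi\colon\R\to[0,1]$ equal $1$ on $(-\infty,1/5]$, vanish on $[1/4,\infty)$, and be linear in between. Define a linear functional on $\alg$ by
\[
Y(\xi)=\sum_n\Delta(n)\sum_{mq=n}\chi(\ell(m))\,\xi(m)\,\tL(q).
\]

\begin{Lemma}\label{lem:Y}
Let $\xi\in\alg$ be bounded.
\begin{enumerate}
\item[(i)] We have $Y(\xi)\ll T^9\sum_m|\xi(m)|/m+\cE$.
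\item[(ii)] Let $g\colon\R\to\C$ be constant on $(-\infty,2t]$, with $|g|\le1$ and with Lipschitz constant $O_t(1)$. Then
$Y\bigl(\xi*(g\circ\ell)\bigr)\ll T^{18}e^{-T/12}\|\xi\|+\cE$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (i) follows from $\tL(q)\le2$ and the second estimate in \eqref{eq:typeI}.

For (ii), note that $\sum_{d>x^{1/6}}|\xi(d)|/d\le e^{-T/12}\|\xi\|$, while $\sum_m|g(\ell(m))|/m\ll T^9$ by \eqref{eq:mertens}. By (i), the part of $\xi$ supported above $x^{1/6}$ contributes an acceptable amount. So assume that $\xi$ is supported on $d\le x^{1/6}$. For such $d$ the function $g_d(v)=g(v)\chi(\ell(d)+v)$ equals $g(0)$ when $v\le2t$, and
\[
Y\bigl(\xi*(g\circ\ell)\bigr)=\sum_d\xi(d)\sum_{n:\,d\mid n}\Delta(n)\sum_{q\mid n/d}\tL(q)\,g_d\bigl(\ell(n)-\ell(dq)\bigr).
\]
Since $\sum_{q\mid n/d}\tL(q)=\ell(n/d)$ and $\ell(n)=1+O(1/\log x)$, the innermost sum equals
\[
g(0)\bigl(1-\ell(d)\bigr)+\sum_{q:\,dq\mid n}\tL(q)\bigl(g_d(1-\ell(dq))-g(0)\bigr)+O_t\Bigl(\frac1{\log x}\Bigr).
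\]
Only terms with $dq\le x^{1-2t}$ are non-zero here, so we may sum over $n$ using \eqref{eq:typeI}. We have $\sum_{q\le x}\tL(q)/q\ll1$, and each modulus $dq$ occurs $O_t(1)$ times. The total is therefore $O(T^9e^{-T/2}\|\xi\|)+\cE$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sieve}}
For $s\in\C$ define $e_s\in\alg$ by $e_s(m)=e^{-s\ell(m)}$. We treat $e_s$ as an $L$-function with values in $\alg$. Up to terms covered by Lemma~\ref{lem:Y}(ii), the quotient $e_s/s$ extends to an invertible function on a disc of radius $T^2$, and this makes the high derivatives of its logarithm small.

Let $\psi\colon\R\to[0,1]$ equal $1$ on $(-\infty,2t]$, vanish on $[3t,\infty)$, and be linear in between. Then
\[
\frac{e_s}s=U(s)+g_s\circ\ell,\qquad\text{where}\quad U(s)=\psi(\ell)\,\frac{e^{-s\ell}-1}s,\quad g_s(v)=\frac{\psi(v)+(1-\psi(v))e^{-sv}}s.
\]
The function $U\colon\C\to\alg$ is entire. When $|s-T|\le T/4$, both $g_s$ and $\partial_sg_s$ satisfy the hypotheses of Lemma~\ref{lem:Y}(ii).

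Let $\Theta=T\mu e_T$ and $F(s)=\Theta*e_s/s$. Then $\|\Theta\|\ll T^{10}$ by \eqref{eq:mertens}, and $F(T)=\delta$ by M\"obius inversion. Hence
\begin{equation}\label{eq:F}
F(s)=\delta+E(s)+I(s),
\end{equation}
where
\[
E(s)=\Theta*\bigl(U(s)-U(T)\bigr),\qquad I(s)=\Theta*\bigl((g_s-g_T)\circ\ell\bigr).
\]

Suppose that $|s-T|\le T^2$. The function
\[
U'(s)(m)=\psi(\ell(m))\int_0^{\ell(m)}ve^{-sv}\,dv
\]
is $O(t^2)$ and is supported on $m\le x^{3t}$. So \eqref{eq:mertens} gives $\|U'(s)\|\ll t^3/\sigma=T^{-15}$, and consequently
\[
\|E'(s)\|\ll T^{-5},\qquad\|E(s)\|\ll T^{-3}.
\]
As $E(s)$ vanishes at $m=1$, its convolution powers of order greater than $1/\sigma$ are zero. Thus
\[
V(s)=(\delta+E(s))^{-1}=\sum_{0\le j\le1/\sigma}(-E(s))^{*j}
\]
is holomorphic in $s$, is a bounded element of $\alg$, and has norm at most $2$.

Put $N(s)=\delta/s+\tL e_s$. The identity $\ell e_s=(\tL e_s)*e_s$ gives $F'=-N*F$. Substituting \eqref{eq:F} and convolving with $V$, we find
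\[
N=-V*E'-V*(I'+N*I).
\]
For $|s-T|\le T/4$ the element $N(s)$ is bounded and $\|N(s)\|\ll1$. Lemma~\ref{lem:Y} now yields
\begin{align*}
Y(V*E')&\ll T^4+\cE&&\text{for }|s-T|\le T^2,\\
Y\bigl(V*(I'+N*I)\bigr)&\ll T^{28}e^{-T/12}+\cE&&\text{for }|s-T|\le T/4,
\end{align*}
uniformly in $s$. Let $k=\lfloor T/100\rfloor$ and
\[
\rho=\frac{(-1)^kT^{k+1}}{k!}N^{(k)}(T)=\delta+\frac{T^{k+1}}{k!}\,\ell^ke^{-T\ell}\,\tL.
\]
Cauchy's estimate on the two discs gives
\begin{equation}\label{eq:Yrho}
Y(\rho)\ll T^{5-k}+4^kT^{29}e^{-T/12}+\cE\ll e^{-T/20}+\cE.
\end{equation}

The function $n\mapsto\sum_{mq=n}\chi(\ell(m))\rho(m)\tL(q)$ is non-negative, and it is at least $1$ at every prime $n>x$. By the definition of $Y$ and the prime number theorem,
\[
\sum_pa(p)\le Y(\rho)+\frac1{2x}\sum_m\rho(m)\sum_{x/m<q\le3x/m}\Lambda(q)=Y(\rho)+(1+o(1))\sum_m\frac{\rho(m)}m.
\]
Finally, Mertens' theorem gives
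\[
\sum_m\frac{\rho(m)}m\le1+\frac{T^{k+1}}{k!}\int_0^\infty v^ke^{-Tv}\,dv+o(1)=2+o(1).
\]
Together with \eqref{eq:Yrho}, this shows that $\sum_pa(p)\le2+O(e^{-T/20})+\cE$. Since $T=t^{-1/8}$, the right side is at most $2+\eta(t)+O_t(R)$ when $t_0$ is small and $x$ is large. \qed

\section{Sieve weights}\label{sec:weights}

From now on we assume \eqref{eq:EH}; it is used only in Lemma~\ref{lem:counts}(ii). We first let $x\to\infty$ and then let $\eps\to0$, keeping all other parameters fixed. Implied constants may depend on the fixed parameters but not on $x$ or $\eps$. We write $o^*(1)$ for a quantity $\zeta$ with $\lim_{\eps\to0}\limsup_{x\to\infty}|\zeta|=0$, and we call $\zeta$ \emph{negligible} if $\limsup_{x\to\infty}|\zeta|\ll_r\eps^r$ for every $r$. Put $z=x^\eps$.

\subsection{Averages over rough tuples}
Let $H\subset\N$ have $k\ge1$ elements, let $w\ge2\max H$, and put $W=\prod_{p\le w}p$. Let $b$ be an integer with $(b+h,W)=1$ for all $h\in H$. Define
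\begin{gather*}
\cN=\{n\in(x,2x]:n\equiv b\bmod W,\ n+h\text{ is $z$-rough for all }h\in H\},\\
Z=\frac xW\prod_{w<p\le z}\Bigl(1-\frac kp\Bigr),\qquad\langle f\rangle=\frac1{(e^\gamma\eps)^kZ}\sum_{n\in\cN}f(n).
\end{gather*}
For a tuple $\mathbf d=(d_h)_{h\in H}$ write $d=\prod_hd_h$, and let $\cN_{\mathbf d}$ be the set of $n\in\cN$ with $d_h\mid n+h$ for all $h$.

\begin{Lemma}\label{lem:counts}
Fix $\theta<1$, $r\ge0$ and $h_0\in H$. The following are negligible, where $\mathbf d$ runs over the tuples of $z$-rough integers with $d\le x^\theta$:
\begin{enumerate}
\item[(i)] $\displaystyle\frac1Z\sum_{\mathbf d}\tau(d)^r\Bigl||\cN_{\mathbf d}|-\frac Zd\Bigr|$;
\item[(ii)] $\displaystyle\frac1Z\sum_{\mathbf d:\,d_{h_0}=1}\tau(d)^r\Bigl||\{n\in\cN_{\mathbf d}:n+h_0\in\PP\}|-\frac{e^\gamma\eps Z}d\Bigr|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{eq:mertens} we have $\sum_{\mathbf d}\tau(d)^r/d\ll\eps^{-O(1)}$. If two entries of $\mathbf d$ share a prime factor, then that prime exceeds $z$ and $\cN_{\mathbf d}$ is empty. Such tuples contribute $O_\eps(1/z)$ in total. For any other tuple, the congruences place $n$ in a single class modulo $Wd$. We sift this class by the primes in $(w,z]$, using Lemma~\ref{lem:fl} with $s=(1-\theta)/(2\eps)$. The relative errors $O(\exp(-s))$ have negligible sum.

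In (i) we take $\beta(p)=k/p$. The main term is $Z/d$, and the remainders sum to at most $x^{(1+\theta)/2+o(1)}=o(Z)$.

In (ii) we sift those $n$ in the class for which $n+h_0$ is prime. The conditions $d_h\mid n+h$, and likewise $p\mid n+h$ for $h\ne h_0$, put $n+h_0$ in reduced residue classes. So we take $\beta(p)=(k-1)/(p-1)$. As $1-\beta(p)=(1-k/p)(1-1/p)^{-1}$, the main term is
\[
(1+o(1))\frac x{\varphi(Wd)\log x}\prod_{w<p\le z}(1-\beta(p))=(1+o(1))\frac{e^\gamma\eps Z}d.
\]
The remainders are errors in the count of primes in $(x+h_0,2x+h_0]$ in reduced classes to moduli $q\le Wx^{(1+\theta)/2}$, and each $q$ occurs with total weight $O_\eps(\tau(q)^k)$. The Cauchy--Schwarz inequality, the trivial bound $O(x/\varphi(q))$ and \eqref{eq:EH} show that they sum to $O_\eps(x/(\log x)^{k+1})=o(Z)$.
\end{proof}

A \emph{sieve function of level $\theta$} in $j$ variables is an expression
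\[
\Psi(m_1,\dots,m_j)=\sum_{d_1\mid m_1,\dots,d_j\mid m_j}\xi(d_1,\dots,d_j)
\]
whose real coefficients are $O(\tau(d_1\cdots d_j)^{O(1)})$ and vanish unless $d_1\cdots d_j\le x^\theta$. Its \emph{mean} is
\[
\mean(\Psi)=\frac1{(e^\gamma\eps)^j}\sum_{d_1,\dots,d_j\ z\text{-rough}}\frac{\xi(d_1,\dots,d_j)}{d_1\cdots d_j}.
\]
In a product of sieve functions in disjoint sets of variables, levels add and means multiply. We say that $\Psi$ is a sieve function \emph{on} $H'\subset H$ if its variables are indexed by $H'$, and we then evaluate it at $m_h=n+h$.

\begin{Proposition}\label{prop:averages}
Let $\Psi$ be a sieve function of some fixed level less than $1$.
\begin{enumerate}
\item[(i)] If $\Psi$ is on $H$, then $\langle\Psi\rangle=\mean(\Psi)+o^*(1)$.
\item[(ii)] If $h_0\in H$ and $\Psi$ is on $H\setminus\{h_0\}$, then $\langle1_\PP(n+h_0)\Psi\rangle=\mean(\Psi)+o^*(1)$.
\item[(iii)] Let $h_0,h_1\in H$ be distinct and let $0<t\le t_0$. If $\Psi\ge0$ is on $H\setminus\{h_0,h_1\}$, has level $t/2$, and has mean $\alpha+o^*(1)$ with $\alpha>0$, then
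\[
\langle1_\PP(n+h_0)1_\PP(n+h_1)\Psi\rangle\le(2+\eta(t))\alpha+o^*(1).
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
For (i) and (ii), expand $\Psi$ and apply Lemma~\ref{lem:counts}. For (iii), apply Theorem~\ref{thm:sieve} with
\[
a(n+h_1)=1_\cN(n)\,1_\PP(n+h_0)\,\Psi,\qquad X=(e^\gamma\eps)^{k-1}Z\,\mean(\Psi).
\]
Expanding $\Psi$ and using Lemma~\ref{lem:counts}(ii) with $\theta=1-t/2$ shows that $R/Z$ is negligible.
\end{proof}

\subsection{Selberg sums}
For a smooth compactly supported $F\colon[0,\infty)\to\R$ and for $0<u<1$, put
\[
\lambda_F(m)=\sum_{d\mid m}\mu(d)F(\ell(d)),\qquad\varpi_u(m)=\sum_{p\mid m,\ p\le x^u}1.
\]
The next computation follows the Fourier method of~\cite{Polymath}.

\begin{Lemma}\label{lem:selberg}
For all such $F$ and $G$ we have
\[
\mean(\lambda_F\lambda_G)=\int_0^\infty F'G'\,dv+o^*(1),\qquad|\mean(\lambda_F^2\varpi_u)|\le C_Fu^2+o^*(1),
\]
where $C_F$ depends only on $F$.
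\end{Lemma}

\begin{proof}
Write $F(v)=\int_\R f(y)e^{-sv}\,dy$ and $G(v)=\int_\R g(y')e^{-s'v}\,dy'$, where $s=1+iy$, $s'=1+iy'$, and $f,g$ decay rapidly. Then $e^\gamma\eps\,\mean(\lambda_F\lambda_G)$ is the integral against $f(y)g(y')$ of
\[
\prod_{p>z}\Bigl(1-\frac{e^{-s\ell(p)}+e^{-s'\ell(p)}-e^{-(s+s')\ell(p)}}p\Bigr).
\]
This product is $O_\eps(1)$ uniformly in $y$ and $y'$. Recall that
\[
\int_\eps^\infty e^{-sv}\frac{dv}v=-\gamma-\log(s\eps)+\Ein(s\eps),\qquad\Ein(\zeta)=\int_0^1(1-e^{-\zeta v})\frac{dv}v.
\]
By Mertens' theorem, as $x\to\infty$ the product tends to
\[
e^\gamma\eps\,\frac{ss'}{s+s'}\,\exp\bigl(\Ein((s+s')\eps)-\Ein(s\eps)-\Ein(s'\eps)\bigr).
\]
The exponential factor tends to $1$ as $\eps\to0$. It is bounded by a fixed polynomial in $|s|$ and $|s'|$, since $|\Ein(\zeta)|\le2+2\log(1+|\zeta|)$ when $\operatorname{Re}\zeta\ge0$. The first claim now follows from dominated convergence and the identity
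\[
\iint f(y)g(y')\frac{ss'}{s+s'}\,dy\,dy'=\int_0^\infty F'G'\,dv.
\]

In the term of $\mean(\lambda_F^2\varpi_u)$ belonging to a prime $p\in(z,x^u]$, the Euler factor at $p$, which was $1+O(1/z)$, is replaced by $(1-e^{-s\ell(p)})(1-e^{-s'\ell(p)})/p$. This has modulus at most $|ss'|\ell(p)^2/p$. Since $\sum_{p\le x^u}\ell(p)^2/p=u^2/2+o(1)$, the same bounds give the second claim.
\end{proof}

\subsection{Maynard weights}
The following is a version of the weights of~\cite{Maynard,BFM}. We include a short proof in our normalization.

\begin{Lemma}\label{lem:maynard}
Let $0<\delta<1/10$ and $L\ge1$. For every sufficiently large $M$ there is a finite linear combination $\Phi$ of products $\lambda_{F_1}(m_1)\cdots\lambda_{F_M}(m_M)$, each of level $\delta$, and there are $\alpha,\alpha'>0$ with the following properties.
\begin{enumerate}
\item[(i)] The mean of $\Phi^2$ is $1+o^*(1)$.
\item[(ii)] Setting any one variable in $\Phi^2$ equal to $1$ gives a sieve function of the other variables with mean $\alpha+o^*(1)$. Setting any two equal to $1$ gives one with mean $\alpha'+o^*(1)$.
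\item[(iii)] We have $M\alpha\ge L$ and $\alpha'\le(1+\delta)\alpha^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix a smooth $f\ge0$ supported in $(1/2,1)$ with $\int f^2=1$, and let $c_0=\int f$. Choose an integer $J\ge8L/(c_0^2\delta)$. For $1\le j\le J$ put
\[
\sigma_j=\frac{2^j\delta}{4JM},\qquad q_j=\frac{2^{-j}}{1-2^{-J}},\qquad F_j(v)=\frac1{\sqrt{\sigma_j}}\int_v^\infty f\Bigl(\frac y{\sigma_j}\Bigr)\,dy.
\]
Then $F_j$ is supported in $[0,\sigma_j]$, its value at $0$ is $c_0\sqrt{\sigma_j}$, and the derivatives $F_j'$ are orthonormal. The number $\beta=\sum_j\sqrt{q_j}\,F_j(0)$ satisfies $M\beta^2\ge c_0^2J\delta/4\ge2L$. Define the symmetric function
\[
\Phi_0(m_1,\dots,m_M)=\sum_{\sigma_{j_1}+\dots+\sigma_{j_M}\le\delta}\ \prod_{i=1}^M\sqrt{q_{j_i}}\,\lambda_{F_{j_i}}(m_i).
\]

Regard $j_1,\dots,j_M$ as independent random variables with law $(q_j)$. The sum $\sum_i\sigma_{j_i}$ has expectation at most $\delta/2$ and variance at most $\sigma_J\delta/2$. Hence it is at most $\delta-2\sigma_J$ with probability tending to $1$ as $M\to\infty$.

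Set $r\in\{0,1,2\}$ of the variables equal to $1$. Then $\Phi_0$ becomes a linear combination of the products $\prod\sqrt{q_{j_i}}\lambda_{F_{j_i}}(m_i)$ over the remaining variables. The coefficients lie in $[0,\beta^r]$, and they equal $\beta^r$ when the remaining $\sigma_{j_i}$ sum to at most $\delta-2\sigma_J$. By Lemma~\ref{lem:selberg} and orthonormality, the square of this combination has mean $I_r+o^*(1)$, where $I_r$ is the expected square of the coefficient. Thus $I_r/\beta^{2r}\to1$ as $M\to\infty$. Take $\Phi=\Phi_0/\sqrt{I_0}$, $\alpha=I_1/I_0$ and $\alpha'=I_2/I_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:measures}}\label{sec:construction}

Let $A=\PP-1$. We construct blocks $Q_1,Q_2,\dots$ of shifts, each with its own Maynard weight. The measure $\nu_l$ uses these weights on the blocks after the $l$th, and uses weights of very small level on the first $l$ blocks. The weights are chosen first, as functions of abstract variables, and the blocks afterwards.

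\subsection{Choosing the weights}
Fix a smooth $G$ supported in $[0,1]$ with $G(0)\ne0$ and $\int(G')^2=1$. Put $G_\sigma(v)=\sqrt\sigma\,G(v/\sigma)$, so that $\int(G_\sigma')^2=1$. We recursively define numbers $t_j$ and $k_j$, and sieve functions $\Psi_{l,j}$ in $k_j$ variables for $0\le l\le j$. Start with $t_0$ as in Theorem~\ref{thm:sieve}, $k_0=0$ and $\Psi_{0,0}=1$.

Let $j\ge1$. Apply Lemma~\ref{lem:maynard} with $\delta=\delta_j=2^{-j-3}\min_{l<j}t_l$ and $L=j^2$, taking the number $M_j$ of variables to be a multiple of $j$ with $M_j\ge j^232^j$. This gives $\Phi_j$ and $\alpha_j$. Put $k_j=k_{j-1}+M_j$ and
\[
\Psi_{l,j}=\Psi_{l,j-1}\,\Phi_j^2\qquad(l<j),
\]
where $\Phi_j$ is evaluated in the $M_j$ new variables.

By the Cauchy--Schwarz inequality, these $j$ functions are all bounded above by one positive linear combination $\Psi_j^+$ of products $\prod_i\lambda_{F_i}(m_i)^2$, each of level no greater than the largest of their levels. By Lemma~\ref{lem:selberg} we can fix $u_j\in(0,1/10)$ so small that
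\[
\Xi_j=\Psi_j^+\sum_{i=1}^{k_j}\varpi_{u_j}(m_i)\qquad\text{satisfies}\qquad|\mean(\Xi_j)|\le\frac1j+o^*(1).
\]
For a number $t_j\le\min\{t_0,u_j\}$ to be specified, put
\[
\Psi_{j,j}=\prod_{i=1}^{k_j}\lambda_{G_\sigma}(m_i)^2,\qquad\sigma=\frac{t_j}{8k_j}.
\]

Let $l<j$ and $m_1,\dots,m_{k_j}\le3x$. If some $m_i$ has a prime factor not exceeding $x^{u_j}$, then $\Psi_{l,j}\le\Xi_j$. Otherwise $\Psi_{j,j}=(\sigma G(0)^2)^{k_j}$, and $\Psi_{l,j}$ is bounded independently of $x$ and $t_j$. In either case
\begin{equation}\label{eq:dominate}
\Psi_{l,j}\le D_j\Psi_{j,j}+\Xi_j,\qquad D_j=C_j\,t_j^{-k_j},
\end{equation}
where $C_j$ does not depend on $x$ or $t_j$. Since $\eta(t)$ decays faster than every power of $t$, we can fix $t_j$ so small that
\begin{equation}\label{eq:tj}
\eta_j:=\eta(t_j)\le\frac1{jD_j^2}.
\end{equation}
This is the step that requires the strength of Theorem~\ref{thm:sieve}. It completes the recursion, and we also put $\eta_0=\eta(t_0)$.

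For all $l\le j$ we now have $\Psi_{l,j}=\Psi_{l,l}\Phi_{l+1}^2\cdots\Phi_j^2$. This function is non-negative, has mean $1+o^*(1)$, and has level at most $t_l/4+\sum_{i>l}2\delta_i\le t_l/2$.

\subsection{Choosing the blocks}
We recursively construct sets $Q_j\subset\N$ with $|Q_j|=M_j$, increasing numbers $w_j>k_j+1$, and residues $b_j$ modulo $W_j=\prod_{p\le w_j}p$. Writing $H_j=(Q_1\cup\dots\cup Q_j)+1$, we require that
\begin{equation}\label{eq:local}
Q_j\subset b_j+W_j\mathbb Z,\qquad(2b_j+1,W_j)=1,\qquad(b_j+h,W_j)=1\quad(h\in H_{j-1}).
\end{equation}
The first two conditions extend the third to all $h\in H_j$. Begin with $w_1=k_1+2$, $b_1=0$, and any set $Q_1$ of $M_1$ positive multiples of $W_1$.

Let $j\ge2$, and choose $w_j>\max\{w_{j-1},k_j+1,2\max H_{j-1}\}$. Take $b_j\equiv b_{j-1}$ modulo $W_{j-1}$. At a prime $p\in(w_{j-1},w_j]$ the coprimality conditions in \eqref{eq:local} exclude at most $k_{j-1}+1<p$ residues, so $b_j$ can be chosen to satisfy them.

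Apply Section~\ref{sec:weights} with $H=H_{j-1}$, $w=w_j$ and $b=b_j$, indexing the $i$th block of $M_i$ variables by $Q_i+1$. For $l<j$ we have $\langle\Psi_{l,j-1}\rangle=1+o^*(1)$. Let $P_{l,j}$ be the probability measure on $\cN$ proportional to $\Psi_{l,j-1}$. If $m>x$ is prime, then $\lambda_F(m)=\lambda_F(1)$ for each $F$ in use. So Proposition~\ref{prop:averages} and Lemma~\ref{lem:maynard} show that, for $l<i<j$ and distinct $c,c'\in Q_i$,
\begin{align}
P_{l,j}(\{n:n+c\in A\})&=\alpha_i+o^*(1),\label{eq:one}\\
P_{l,j}(\{n:n+c\in A,\ n+c'\in A\})&\le(2+\eta_l)(1+\delta_i)\alpha_i^2+o^*(1).\label{eq:two}
\end{align}
Moreover, \eqref{eq:dominate} gives
\[
\Psi_{l,j-1}\le D_i\Psi_{i,j-1}+\Xi_i\,\Phi_{i+1}^2\cdots\Phi_{j-1}^2.
\]
The last term is non-negative, has level less than $1/2$, and has mean at most $1/i+o^*(1)$. Hence, uniformly over all $\cN'\subset\cN$,
\begin{equation}\label{eq:three}
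P_{l,j}(\cN')\le D_iP_{i,j}(\cN')+\frac1i+o^*(1).
\end{equation}

Fix $\eps$, and then $x>\max Q_{j-1}$, so that the finitely many error terms in \eqref{eq:one}--\eqref{eq:three} are at most $1/j$. On $\cN$ the weights are $O_\eps(1)$, while their sums tend to infinity with $x$. So we may also assume that every atom of every $P_{l,j}$ has mass at most $1/(2M_j^2)$.

For each $0\le l<j$, draw $M_j/j$ points from $P_{l,j}$, all independently, and call the resulting set $Q_{l,j}$. The probability that two of the $M_j$ points coincide is at most $1/4$. For each $l$, and for each of the $2^j$ possible values of $(A-n)\cap[1,j]$, compare the frequency of that value in the sample with its probability under $P_{l,j}$. By Chebyshev's inequality, the probability that one of these differences exceeds $4^{-j}$ is at most
\[
j2^j\cdot\frac{16^jj}{4M_j}\le\frac14.
\]
Fix an outcome in which neither event occurs, and put $Q_j=\bigcup_{l<j}Q_{l,j}$. This set has $M_j$ elements and satisfies \eqref{eq:local}.

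\subsection{Passing to the limit}
By a diagonal argument there is an infinite set $\mathcal J\subset\{2,3,\dots\}$ along which, for every $l$, the push forward of $P_{l,j}$ under $n\mapsto A-n$ converges to a probability measure $\nu_l$ on $\Omega$.

We check that $\nu_l$ is $(2+\eta_l)$-regular, using the sets $Q_{l,j}$ and the numbers $\alpha_j$ with $j\in\mathcal J$ and $j>l$. We have $\min Q_{l,j}\to\infty$ and $\alpha_j|Q_{l,j}|=\alpha_jM_j/j\ge j$. The choice of the samples gives (R1). Letting $j\to\infty$ in \eqref{eq:one} and \eqref{eq:two} shows that
\[
\nu_l([c])=\alpha_i,\qquad\nu_l([c,c'])\le(2+\eta_l)(1+\delta_i)\alpha_i^2
\]
for all $i>l$ and all distinct $c,c'\in Q_i$. Since $\delta_i\to0$, these give (R2) and (R3).

Finally, suppose that $\nu_l([S])>0$. By \eqref{eq:three} we have $\nu_l([S])\le D_i\nu_i([S])+1/i$ for every $i>l$. Using \eqref{eq:tj}, we conclude that for all large $i$
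\[
\nu_i([S])^2\ge\frac{(\nu_l([S])-1/i)^2}{D_i^2}\ge i\,\eta_i\,\bigl(\nu_l([S])-1/i\bigr)^2>\eta_i.
\]
This is \eqref{eq:compatible}, and the proof of Theorem~\ref{thm:measures} is complete. \qed

\section{Open Questions}\label{sec:questions}

\subsection{Sumsets}
The unconditional problem remains open. By Example~\ref{ex:sharp}, one $\kappa$-regular measure with $\kappa>2$ is not enough to settle it, so even the following seems to need further information about the primes.

\begin{Question}
Is there a fixed $\theta<1$ for which \eqref{eq:EH} implies that the primes contain a sumset of two infinite sets?
\end{Question}

The second case in the proof of Theorem~\ref{thm:criterion} produces more than is claimed, but we cannot decide which case occurs. Both conclusions in the next question hold under the prime tuples conjecture~\cite{Granville,TZ}.

\begin{Question}
Does the Elliott--Halberstam conjecture imply that there is an infinite set $B$ with $b+b'+1$ prime for all distinct $b,b'\in B$? Does it imply that the primes contain a sum of three infinite sets?
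\end{Question}

\subsection{Sieves}
We have not tried to optimize the exponent $1/9$.

\begin{Question}
How fast does the best possible constant in Theorem~\ref{thm:sieve} tend to $2$ as $t\to0$?
\end{Question}

\end{document}
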